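\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}\newcommand{\BE}{\mathbb E}\newcommand{\BH}{\mathbb H}
\newcommand{\BL}{\mathbb L}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BV}{\mathbb V}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}\newcommand{\CS}{\mathcal S}\newcommand{\CX}{\mathcal X}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Abar}{\overline{\mathcal A}}\newcommand{\Ebar}{\overline{\mathcal E}}
\newcommand{\Mbar}{\overline M}
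\newcommand{\sA}{\mathsf A}\newcommand{\sF}{\mathsf F}\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}\newcommand{\sT}{\mathsf T}\newcommand{\sW}{\mathsf W}
\newcommand{\Lat}{\mathsf{Lat}}\newcommand{\QMod}{\mathsf{QMod}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\operatorname{ev}}\newcommand{\av}{\operatorname{av}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\Th}{\mathrm{Th}}
\newcommand{\gl}{\mathrm{gl}}\newcommand{\e}{\mathbf e}

\begin{document}
\title[Degenerating abelian varieties and modular forms]
{Gromov-Witten theory of degenerating abelian varieties\\ and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how far the modularity of the Gromov-Witten theory of families of abelian
varieties extends to the boundary. We prove that the virtual classes of the Hodge
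loci of an even unimodular variation of Hodge structure of level two form a
quasimodular form in cohomology whenever all degenerations are of type II. The
codimension of the cycles and the depth of the boundary are arbitrary. Hence the
cycles of homomorphisms on $\mathcal A_g\times\mathcal A_h$ extend to a
quasimodular form of weight $2gh$ on any product of smooth toroidal
compactifications, away from the corner where both factors degenerate.
Oberdieck's quasimodularity conjecture follows in cohomology.

At the corner modularity fails. We evaluate a genus $2$ logarithmic Gromov-Witten
series of degenerating abelian surfaces in closed form, and show that it is not a
linear combination of quasimodular forms of any weights and levels.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $\pi:\CX\to\CA_h$ be the universal principally polarized abelian variety of
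dimension $h$. Oberdieck \cite{O} conjectured that the Gromov-Witten classes of
$\pi$ are the Fourier coefficients of quasimodular forms, and verified this in
genus $2$ after tautological projection.

Up to translation, a map from a smooth curve $C$ to an abelian variety $X$ is a
Hodge class in $H^1(C,\BZ)\otimes H_1(X,\BZ)$. As long as $C$ and $X$ stay smooth,
modularity in cohomology is therefore explained by the theory of Kudla and Millson
\cite{KM}. The difficulty lies at the boundary, and two problems about the boundary
are posed in \cite[Section 1.10]{O}:
\begin{itemize}
\item[(i)] Does quasimodularity persist for the logarithmic Gromov-Witten classes
of a toroidal compactification of $\pi$?
\item[(ii)] Do the virtual cycles of homomorphisms on $\CA_g\times\CA_h$ have
natural compactifications with quasimodular generating series, for all $g$ and $h$?
\end{itemize}
We show that the answer to (ii) is yes in cohomology when one factor is
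compactified, and that the answer to (i) is no already for $g=h=2$. The positive
answer is a case of a general theorem on degenerating Hodge structures, which we
state first.

\subsection{Hodge loci}\label{subsec:setup}
Let $S$ be a smooth separated Deligne-Mumford stack of finite type over $\BC$, and
let $j:S^\circ\to S$ be the complement of a normal crossings divisor $D$. Let $\BV$
be a polarized variation of integral Hodge structure on $S^\circ$ of rank $2k$ with
Hodge types $(1,-1),(0,0),(-1,1)$. We assume that the polarization is even and
unimodular, and choose its sign so that $Q(v)=\frac12(v,v)$ is positive on real
classes of type $(0,0)$.

\begin{defn}
The variation $\BV$ is of \emph{type II} if its local monodromies are unipotent
and, at every point of $D$, the logarithms $N_1,\dots,N_r$ of the monodromies around
the branches of $D$ satisfy $(N_1+\dots+N_r)^2=0$.
\end{defn}

Let $\overline{\mathcal V}$ be the Deligne extension of $\BV\otimes\CO$ and set
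\[ \BL=j_*\BV,\qquad \CN=\overline{\mathcal V}/F^0\overline{\mathcal V},\qquad
c=\rk\CN. \]
The \'etal\'e space $p:|\BL|\to S$ is locally isomorphic to $S$, and the map
$\BL\to\CN$ defines a holomorphic section $s$ of $p^*\CN$. The Hodge locus of
degree $d$ is
\[ Z_d=\{v\in|\BL| : s(v)=0,\ Q(v)=d\}. \]
Its virtual class $[Z_d]^\vir$ is the localized Euler class of $s$, a Borel-Moore
class of complex codimension $c$. If $\BV$ is of type II, then $Z_d\to S$ is proper
(Corollary~\ref{cor:proper}).

An \emph{insertion of degree $\ell$} is a closed smooth differential form $\alpha$ on
$|\BL|$ which is a homogeneous polynomial of degree $\ell$ in the sheet. That is, the
assignment $v\mapsto\alpha(v):=v^*\alpha$ comes from a sheaf homomorphism from
$\mathrm{Sym}^\ell\BL$ to the closed forms on $S$.

\subsection{Main theorem}
Let $\QMod=\BC[G_2,G_4,G_6]$ be the ring of quasimodular forms, graded by weight,
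where $G_2=-\frac1{24}+\sum_{n\ge1}\sigma_1(n)q^n$. Cohomology is taken with complex
coefficients.

\begin{thm}\label{thm:main}
If $\BV$ is of type II and $\alpha$ is an insertion of degree $\ell$, then
\[ \sum_{d\ge0}p_*\big(\alpha\cap[Z_d]^\vir\big)\,q^d\ \in\
H^*(S)\otimes\QMod_{k+\ell}. \]
\end{thm}

No boundary corrections are added to the cycles.

The proof needs no estimates for the Kudla-Millson form near $D$. We regard the Thom
class of $\CN$ as a class in a finite-dimensional cohomology group which depends on
the modular parameter $\tau$. These groups are permuted by $\SL_2(\BR)$ through the
Weil representation, and the Thom class is covariant under the Borel subgroup. It
has only finitely many components under $\mathrm{SO}(2)$, and this forces
quasimodularity.

\subsection{Homomorphisms and Gromov-Witten classes}
Let $\Abar_g$ and $\Abar_h$ be smooth toroidal compactifications, and consider the
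complement of the corner
\[ S_{g,h}=(\Abar_g\times\CA_h)\cup(\CA_g\times\Abar_h). \]
Take for $\BV$ the local system $\mathrm{Hom}(H_1(X),H_1(G))$, where $G$ and $X$ are
the two universal families. Over $\CA_g\times\CA_h$ the space $Z_d$ parametrizes the
homomorphisms $\phi$ with $\frac12\mathrm{tr}(\phi^\dagger\phi\,|\,H_1)=d$. Over the
boundary it parametrizes homomorphisms from the abelian member of the pair to the
semi-abelian one.

\begin{thm}\label{thm:hom}
For all $g,h\ge1$ we have
$\sum_{d\ge0}p_*[Z_d]^\vir q^d\in H^{2gh}(S_{g,h})\otimes\QMod_{2gh}$.
\end{thm}

For $2g-2+n>0$ and $\Gamma\in H^*(\CX^{\times n})$ let
\[ \CC_g(\Gamma)\in H^*(\Mbar_{g,n}\times\CA_h)[[q]] \]
be the series whose $q^d$-coefficient is the pushforward of
$\ev^*(\Gamma)\cap[\Mbar_{g,n}(\pi,d)]^\vir$. As in \cite{O}, the class $\Gamma$ has
\emph{multiplicity} $m$ if multiplication by $a\in\BZ$ acts on it by $a^m$.

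\begin{cor}\label{cor:GW}
If $\Gamma$ has multiplicity $m$, then
$\CC_g(\Gamma)\in H^*(\Mbar_{g,n}\times\CA_h)\otimes\QMod_{h(2g-2)+m}$.
\end{cor}

This is the cohomological form of the quasimodularity conjecture of
\cite[Section 1.3]{O}, with the weight predicted there.

\subsection{The genus $2$ formula at the corner}
Let $\Ebar\to\Abar_1=\Mbar_{1,1}$ be the universal curve, with the logarithmic
structure of its nodal fiber. The family
\[ \overline\pi:\Ebar\times\Ebar\to\Abar_1\times\Abar_1 \]
is the standard toroidal model of the universal abelian surface over the closure of
the product locus. Define $\overline\CC_g(\Gamma)$ as above, using logarithmic stable
maps \cite{AC,GS} to the fibers of $\overline\pi$ whose markings have contact order
zero. Let $\sigma$ be the class of the zero section, and let
\[ \gl:\Mbar_{1,1}\times\Mbar_{1,1}\to\Mbar_{2,1} \]
attach two genus $1$ tails to a three-pointed line.

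\begin{thm}\label{thm:corner}
We have
\[ \int_{\Mbar_{1,1}^2\times\Abar_1^2}\gl^*\,\overline\CC_2(\sigma)
=2G_2^4-\Xi, \]
where
\[ \Xi=\sum_{a_i,b_i\ge1}\min(a_1a_2a_3a_4,\,b_1b_2b_3b_4)\,
q^{a_1b_1+\dots+a_4b_4}=q^4+8q^5+44q^6+144q^7+\ldots \]
This series is not a finite linear combination of quasimodular forms, of any weights
and for any subgroups of finite index in $\SL_2(\BZ)$.
\end{thm}

Virtual classes are compatible with base change. So quasimodularity fails for every
toroidal model of $\CX\to\CA_2$ which restricts to $\overline\pi$. (On the invariance
of logarithmic Gromov-Witten theory under a change of model, see \cite{AW}.) The
defect $\Xi$ consists of the hyperbolic terms of the Kronecker-Hurwitz class number
relation.

\subsection{Earlier work}
For $D=\emptyset$ and $\alpha=1$, Theorem~\ref{thm:main} is due to Kudla and Millson
\cite{KM}. The interpretation of their form as a Thom form is due to Garc\'ia
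\cite{Ga1} and Branchereau \cite{Br}. Funke and Millson \cite{FM} studied these theta
series with coefficients at the Borel-Serre boundary, where the passage from a lattice
to an isotropic subquotient also appears.

That degenerations produce quasimodular or mock modular forms is known for divisors
\cite{Gr,EGT,Ga2} and for special cycles on ball quotients; see the survey \cite{GT}.
The case $h=1$ of Corollary~\ref{cor:GW} goes back to Oberdieck and Pixton \cite{OP},
who treated a fixed elliptic curve. The modularity in cohomology of the genus $1$
series with a point insertion, conjectured by Greer and Lian \cite{GL}, was proved by
Garc\'ia, Greer and Iribar L\'opez \cite{GGI} and by Yao \cite{Yao}; a further proof
by Cheek, Tamura and Xia is reported in \cite{GGI}. Arg\"uz \cite{Ar} has conjectured
mock modularity for logarithmic invariants of elliptic fibrations.

The complex of Section~\ref{subsec:theta} is built on the classical lattice model of
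the Weil representation \cite{Weil}. Line bundles on powers of an elliptic curve
attached to indefinite or degenerate forms are used in a different context in
\cite{GKMP}.

\subsection{Future directions}
Our positive results are in cohomology. We do not prove the conjectures of \cite{O} in
the Chow ring, and we do not treat the holomorphic anomaly equation. The failure in
Theorem~\ref{thm:corner} is established only for $g=h=2$, and it occurs where both the
curve and the abelian variety have torus rank $2$. We expect, but do not prove, that
the logarithmic classes $\overline\CC_g(\sigma)$ are quasimodular over the locus where
the target has torus rank at most $1$.

\section{Preliminaries on degenerating lattices}\label{sec:prelim}
\subsection{Conventions}
We write $\e(z)=\exp(2\pi iz)$ and $q=\e(\tau)$. In
Sections~\ref{sec:prelim}--\ref{sec:proof} the variation $\BV$ is of type II.

By Chow's lemma and resolution of singularities there is a proper, surjective,
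generically finite map $S'\to S$ from a smooth variety on which the preimage of $D$ has
simple normal crossings. Pullback to $S'$ is injective on cohomology. It commutes with
forming $\CN$, and also $\BL$, because the stalk $\BL_x$ is the kernel of any positive
combination of the $N_i$ (see the proof of Lemma~\ref{lemma:hodge}). So we assume from
now on that $S$ is a variety and that $D$ has simple normal crossings. We fix a smooth
Hermitian metric on $\CN$.

The signature $2k-4c$ of $\BV$ is divisible by $8$, so $k$ is even. The involution
$v\mapsto-v$ preserves $[Z_d]^\vir$ and multiplies $\alpha$ by $(-1)^\ell$. Hence the
series in Theorem~\ref{thm:main} vanishes for odd $\ell$, and we assume that
\[ w:=k+\ell\ \text{ is even.} \]

\subsection{The stalks of $\BL$}
Let $\Lat$ be the following category. An object is a free abelian group $M$ of finite
rank with an even symmetric bilinear form, with radical $U$, such that $W=M/U$ is
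unimodular and
\[ \tfrac12\rk W+\rk U=k. \]
A morphism $M\to M'$ is an isometric embedding whose image is the orthogonal
complement of $U$ in $M'$. For such a morphism $U'\subset U$. It follows that morphisms
are closed under composition.

For $x\in S$ let $U_x$ be the radical of $\BL_x$, and let
$F_x=\ker(s_x:\BL_{x,\BR}\to\CN_x)$.

\begin{lemma}\label{lemma:hodge}
Let $x\in S$.
\begin{itemize}
\item[(a)] $\BL_x$ is an object of $\Lat$, and $\BL_x\to\BL_{x'}$ is a morphism of
$\Lat$ for $x'$ near $x$.
\item[(b)] $Q$ is positive definite on $F_x$.
\item[(c)] For $u\in U_x$ we have
$\sup\{|(u,z)| : z\in F_{x'},\ Q(z)\le1\}\to0$ as $x'\to x$.
\end{itemize}
\end{lemma}
\begin{proof}
All positive combinations $N$ of the $N_i$ have the same weight filtration
$\sW_\bullet$ \cite{CK}. Since $N^2=0$ we have $\sW_{-1}=\mathrm{im}\,N$ and
\[ \sW_0=\ker N=\textstyle\bigcap_i\ker N_i=\sW_{-1}^\perp. \]
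So $\BL_x$ is the orthogonal complement of the primitive isotropic sublattice
$U_x=\BV\cap\sW_{-1}$ of an even unimodular lattice. This gives (a).

By Schmid's theorem \cite{Sch} the limit Hodge filtration at $x$ defines a mixed Hodge
structure, and $\sW_0/\sW_{-1}$ is polarized by the given form. A vector $z\in F_x$ maps
to a real class of type $(0,0)$ in this quotient. If that class is zero, then $z$ is a
real vector in $F^0\sW_{-1}$, hence zero. This gives (b).

Let $t_1,\dots,t_r$ be equations of the branches of $D$ at $x$. The norm estimates of
Cattani, Kaplan and Schmid \cite[Section 5]{CKS} show that the Hodge norm of an invariant
flat section $u\in\sW_{-1}$ satisfies
\[ \|u\|^2\le C/\min_i\big|\log|t_i|\big| \]
on $S^\circ$ near $x$. At $x'\in D$ let $\|u\|$ be the Hodge norm of the class of $u$ in
$\BL_{x'}/U_{x'}$. By \cite{Sch} it is the limit of the Hodge norms along a disc through
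$x'$ which meets $S^\circ$. So $\|u\|\to0$ as $x'\to x$ in $S$. Now (c) follows from
$|(u,z)|\le\|u\|\sqrt{2Q(z)}$ for $z\in F_{x'}$.
\end{proof}

By (a) the space $|\BL|$ is Hausdorff. Let $M$ be a lattice of sections of $\BL$ near a
compact set, which injects into every stalk there. By (b) and compactness there is $C>0$
such that, for all $x$ in this set,
\begin{equation}\label{coercive}
Q(z)+C|s_x(z)|^2\ge C^{-1}|z|^2,\qquad z\in M_\BR.
\end{equation}

\begin{cor}\label{cor:proper}
The map $Z_d\to S$ is proper.
\end{cor}
\begin{proof}
Let $v\in Z_d$ lie over a point close to $x$. By (c) the integers $(u,v)$ vanish for $u$
in a basis of $U_x$, so $v\in\BL_x$. By \eqref{coercive} only finitely many such $v$
occur.
\end{proof}

\subsection{Cochains}
Choose a smooth triangulation of $S$ in which the closed strata of $D$ are
subcomplexes, and pass to its barycentric subdivision. Since $H_*(S)$ is
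finite-dimensional, it suffices to prove Theorem~\ref{thm:main} after restriction to a
finite subcomplex $\Sigma$. We fix one.

For a closed simplex $\Delta$ put $M_\Delta=H^0(\Delta,\BL)$. This is the stalk of $\BL$
at the vertex of $\Delta$ in the deepest stratum. If $\Delta'\subset\Delta$ is a face, or
a simplex of a further barycentric subdivision, then $M_\Delta\to M_{\Delta'}$ is a
morphism of $\Lat$.

Let $\sF$ be a contravariant functor from $\Lat$ to bounded complexes. The spaces
$\prod_{\dim\Delta=n}\sF(M_\Delta)$, with the simplicial coboundary, form a double
complex. We denote its total complex by $C(\Sigma,\sF)$ and the cohomology by
$H(\Sigma,\sF)$. Quasi-isomorphisms of functors induce isomorphisms on $H(\Sigma,-)$, and
the constant functor $\BC$ gives $H^*(\Sigma)$.

If $\Sigma'$ is an iterated barycentric subdivision, summing over the pieces of each
simplex defines a chain map
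\begin{equation}\label{subdiv}
C(\Sigma',\sF)\to C(\Sigma,\sF).
\end{equation}
It is natural in $\sF$, and for constant $\sF$ it induces the usual isomorphism.

\section{The theta complex}
We define four functors $\sT,\sA,\sK_\tau,\sK^0_\tau$ on $\Lat$. The Thom class lives in
$\sT$, and $\sA$ records Fourier expansions. The group $\SL_2(\BZ)$ permutes the complexes
$\sK_\tau$, and $\SL_2(\BR)$ permutes the complexes $\sK^0_\tau$.

\subsection{Coefficients}
Let $M\in\Lat$ have basis $e_i$. From now on $x,y,\xi$ denote vectors in $M_\BR$. Let
$\Omega(M)$ be the finite-dimensional space of polynomials in the anticommuting variables
$dx^i$ and the commuting variables $\xi^i$ which have degree at most $\ell$ in $\xi$. The
cohomological degree is the degree in $dx$. We write $\nu$ for the total degree in $dx$
and $\xi$. On smooth functions $M_\BR\to\Omega(M)$ we use the differential
\[ \partial=\sum_i dx^i\Big(\frac{\partial}{\partial x^i}
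-\frac{\partial}{\partial\xi^i}\Big). \]
It commutes with multiplication by polynomials in $x+\xi$. The variable $\xi$ only carries
the insertion, and can be ignored when $\ell=0$.

\subsection{The Thom cocycle}
Let $\sT(M)$ be the complex of smooth functions $\varphi:M_\BR\to\Omega(M)$ whose
derivatives of all orders have polynomial growth, and whose support lies in
\[ \{|x|^2\le C(Q(x)+C)\} \]
for some $C$. It is a functor under pullback.

Choose a Thom form $\Th$ on $\CN$ supported in the disc bundle of radius $\varepsilon$.
For each simplex we have the map $s:\Delta\times M_{\Delta,\BR}\to\CN$, which is linear in
the second factor. Integrating along $\Delta$, put
\[ \varphi_\Delta=\int_\Delta s^*\Th\wedge\alpha(x+\xi). \]
By \eqref{coercive} this lies in $\sT(M_\Delta)$. By Stokes' theorem the $\varphi_\Delta$
form a cocycle, with the usual signs. Two Thom forms differ by the differential of a form
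with compact vertical support. Hence the class
\[ \Phi=[\varphi]\in H(\Sigma,\sT) \]
does not depend on $\Th$. It is compatible with \eqref{subdiv}.

For $a>0$ let $[a]^*$ be the operator which rescales $x$, $dx$ and $\xi$ by $a$. A
rescaled Thom form is again a Thom form, so
\begin{equation}\label{scaling}
[a]^*\Phi=a^\ell\Phi.
\end{equation}

\subsection{Fourier expansions}
Let $\Pi(M)$ be the set of functions on $M_\BR$ of the form
\[ f(x)=Q(x)+l_f(x)+f(0),\qquad l_f\in\mathrm{Hom}(M,\BZ),\quad f(0)\in\BZ. \]
The group $M$ acts on $\Pi(M)$ by translation. Let $\sA(M)$ be the complex of
$M$-equivariant families $(\phi_f)_{f\in\Pi(M)}$ of smooth functions $M_\BR\to\Omega(M)$
with the following properties, uniformly in $f$:
\begin{itemize}
\item[(S)] for some $C$ we have $|df(x)|^2\le C(f(x)+C)$ on the support of $\phi_f$;
\item[(G)] $\phi_f$ and each of its derivatives is bounded by a polynomial in $|f(x)|$.
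\end{itemize}
For $M\to M'$ the restriction of $\phi'\in\sA(M')$ is
$\phi_f=\sum_{f'|_M=f}\phi'_{f'}|_{M_\BR}$. At a given $x$ the covectors $df'(x)$ lie in a
coset of a lattice. So by (S) the number of nonzero terms is bounded by a polynomial in
$|f(x)|$, and $\sA$ is a functor.

Let $\sA^+(M)\subset\sA(M)$ consist of the families supported on those $f$ for which
$l_f|_U\ne0$. Since $U'\subset U$ for every morphism, $\sA^+$ is a subfunctor.

For $b\in\BZ$ define $\sA^+_{<b}\subset\sA_{<b}$ in the same way, except that $\phi_f$ is
given only on the open set $\{f<b\}$.

\begin{lemma}\label{lemma:A+}
The complexes $\sA^+(M)$ and $\sA^+_{<b}(M)$ are acyclic.
\end{lemma}
\begin{proof}
Fix a basis of $U$. If $l_f|_U\neq0$, choose a basis vector or its negative, $u$, with
$l_f(u)\ge1$. We let $u$ depend only on $l_f|_U$, which is invariant under translation.
Then
\[ f(x-tu)=f(x)-t\,l_f(u),\qquad df(x-tu)=df(x). \]
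Let $i_u$ be contraction of $dx$ with $u$, and put
\[ (H\phi)_f(x,\xi)=\int_0^\infty(i_u\phi_f)(x-tu,\xi+tu)\,dt. \]
By (S) the integrand vanishes for $t>f(x)+C$. So $H$ preserves (G). It preserves (S)
because along the ray $df$ is constant and $f$ decreases. For the same reason it is
defined on $\sA^+_{<b}$. Cartan's formula gives $\partial H+H\partial=\mathrm{id}$.
\end{proof}

For $v\in M$ put $f_v(x)=Q(x+v)$, and define a chain map
\[ \iota:\sT(M)\to\sA(M),\qquad
(\iota\varphi)_f(x)=\sum_{v\in M:\,f_v=f}\varphi(x+v). \]
It does not commute with restriction along $M\to M'$. The discrepancy consists of the
terms with $v\in M'\setminus M$. These $v$ are not orthogonal to $U$, so the discrepancy
lies in $\sA^+(M)$. Thus $\iota$ induces a natural transformation $\sT\to\sA/\sA^+$. By
Lemma~\ref{lemma:A+} the class $\iota\Phi$ has a unique lift
\[ \widetilde\Phi\in H(\Sigma,\sA). \]

Finally, consider the natural transformation
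\[ \val:\sA\to\BC((q)),\qquad \phi\mapsto\sum_f\phi_f(0)_{\nu=0}\;q^{f(0)}. \]
By (S) and (G) these series have coefficients of polynomial growth. On $\sA_{<b}$ the
map $\val$ is defined modulo $q^b$.

\subsection{The action of $\SL_2(\BZ)$}\label{subsec:theta}
Let $\sK(M)$ be the space of smooth functions $\Theta:M_\BR\times M_\BR\to\Omega(M)$ such
that
\[ \Theta(x+\lambda,y+\mu)
=\e\big(\tfrac12[(x,\mu)-(\lambda,y)-(\lambda,\mu)]\big)\Theta(x,y),
\qquad\lambda,\mu\in M. \]
It is a functor under restriction, and it is preserved by the operators
\[ P_i=\frac\partial{\partial x^i}-\pi\sqrt{-1}\,(e_i,y),\qquad
R_i=\frac\partial{\partial y^i}+\pi\sqrt{-1}\,(e_i,x). \]
For $\tau$ in the upper half plane $\BH$, let $\sK_\tau(M)$ be this space with the
differential
\[ D_\tau-\sum_i dx^i\frac\partial{\partial\xi^i},\qquad
D_\tau=\sum_i dx^i(P_i-\tau R_i). \]
The symbol at a real covector $(\chi,\chi')\ne0$ is exterior multiplication by a nonzero
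multiple of $\chi-\tau\chi'$. So $\sK_\tau(M)$ is an elliptic complex on a compact torus,
and its cohomology is finite-dimensional.

The formula
\[ \CZ_\tau\phi\,(x,y)=\sum_f\phi_f(x)\,\e\big(\tau f(x)+l_f(y)+\tfrac12(x,y)\big) \]
converges by (S) and (G), and defines a natural transformation $\sA\to\sK_\tau$. It is a
chain map because $P_i-\tau R_i$ annihilates each exponential. If we set
$\val(\Theta)=\Theta(0,0)_{\nu=0}$, then $\val(\CZ_\tau\phi)$ is the value of the series
$\val(\phi)$ at $\tau$.

Since $M$ is even, $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)
\in\SL_2(\BZ)$ acts on $\sK(M)$ by
\[ (\gamma\Theta)(x,y)=\Theta(ax+cy,bx+dy). \]
This action is natural in $M$ and preserves $\val$. The chain rule gives
$P_i\gamma=\gamma(aP_i+bR_i)$ and $R_i\gamma=\gamma(cP_i+dR_i)$. With
$J(\gamma,\tau)=c\tau+d$ we obtain
\begin{equation}\label{intertwine}
D_{\gamma\tau}\circ\gamma=J(\gamma,\tau)^{-1}\,\gamma\circ D_\tau.
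\end{equation}

\subsection{The action of $\SL_2(\BR)$}
The torus $(U_\BR/U)^2$ acts on $\sK_\tau(M)$ by translations. Let $\sK^0_\tau(M)$ be the
invariant subcomplex and let $\av:\sK_\tau\to\sK^0_\tau$ be the average. We make
$\sK^0_\tau$ a functor by first restricting and then averaging. Since $U'\subset U$, the
map $\av$ is natural. It commutes with $\SL_2(\BZ)$.

\begin{lemma}\label{lemma:av}
The map $\av$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Consider the eigenspace of a nonzero character $(\chi,\chi')\in\mathrm{Hom}(U,\BZ)^2$.
Choose $u$ in a fixed basis of $U$ with $(\chi(u),\chi'(u))\ne0$. On the eigenspace, the
anticommutator of $i_u$ with the differential is
\[ 2\pi i\big(\chi(u)-\tau\chi'(u)\big)-\partial^\xi_u, \]
where $\partial_u^\xi$ is the derivative in $\xi$ along $u$. The scalar is bounded away
from zero independently of the character, and $\partial^\xi_u$ is nilpotent. So the
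eigenspaces have contractions given by uniformly bounded endomorphisms of $\Omega(M)$.
Their sum preserves smooth functions and contracts the kernel of $\av$.
\end{proof}

We recall the lattice model of the Weil representation \cite{Weil}. For an even unimodular
lattice $W$, the map
\[ \psi\mapsto\sum_{v\in W}\psi(x+v)\,\e\big((v,y)+\tfrac12(x,y)\big) \]
identifies the Schwartz space $\CS(W_\BR)$ with the smooth quasi-periodic functions on
$W_\BR^2$. The action of $\SL_2(\BZ)$ on these functions extends to a continuous
representation $\omega$ of $\SL_2(\BR)$ on $\CS(W_\BR)$, with
\[ \omega\begin{pmatrix}1&b\\0&1\end{pmatrix}\psi=\e(bQ)\psi,\qquad
\omega\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}\psi(x)=a^{\frac12\rk W}\psi(ax)
\quad(a>0). \]
Let $B$ be the group generated by these matrices. Together with $\SL_2(\BZ)$ it generates
$\SL_2(\BR)$.

We thus have $\sK^0_\tau(M)=\CS(W_\BR)\otimes\Omega(M)$, and in this description
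$D_\tau=d-2\pi i\tau\,dQ$. For $g\in\SL_2(\BR)$ put
\[ \rho(g,\tau)=\omega(g)\otimes J(g,\tau)^{-\nu}. \]

\begin{prop}\label{prop:SL2R}
The maps $\rho(g,\tau)$ are natural isomorphisms $\sK^0_\tau\to\sK^0_{g\tau}$, and
$\rho(gg',\tau)=\rho(g,g'\tau)\rho(g',\tau)$.
\end{prop}
\begin{proof}
The cocycle relation is clear. So it suffices to treat $g\in\SL_2(\BZ)$ and $g\in B$.
Relation \eqref{intertwine} also holds for $\omega(g)$ with $g\in B$, by the formulas
above. The operator $D_\tau$ raises $\nu$ by one, while $\sum dx^i\partial/\partial\xi^i$
preserves $\nu$. Hence $\rho(g,\tau)$ is a chain map.

Naturality is already known for $\SL_2(\BZ)$. Let $M\to M'$ be a morphism. In the theta
series of $\psi\in\CS(W'_\BR)$, the average over $y$ keeps the terms with $v\in M/U'$. The
average over $x$ then turns the sum over $U/U'$ into an integral. So the transition map is
\[ \psi\mapsto\Big(x\mapsto\int_{(U/U')_\BR}\psi(x+u)\,du\Big),\qquad x\in(M/U')_\BR, \]
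where $U/U'$ has covolume $1$. It commutes with $B$, because $\rk W=\rk W'-2\rk(U/U')$.
\end{proof}

By the same computation $\av\circ\CZ_\tau$ vanishes on $\sA^+$, and
\begin{equation}\label{average}
\av\,\CZ_\tau\,\iota\varphi=\e(\tau Q)\,\overline\varphi,\qquad
\overline\varphi(x)=\int_{U_\BR}\varphi(x+u)\,du.
\end{equation}
Here $\varphi$ is integrated as an $\Omega(M)$-valued function. We have obtained a
commutative diagram of functors
\[
\begin{tikzcd}
& \sA \ar{r}{\CZ_\tau}\ar{d}{\simeq} & \sK_\tau\ar{r}{\val}\ar{d}{\av}[swap]{\simeq}
& \BC\\
\sT\ar{r}{\iota} & \sA/\sA^+\ar{r} & \sK^0_\tau.
\end{tikzcd}
\]

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Consider the series
\[ \mathcal F=\val(\widetilde\Phi)\in H^*(\Sigma)((q)). \]
We first identify its coefficients and then determine its transformation law.

\subsection{The coefficients}
\begin{prop}\label{prop:coeff}
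We have $\mathcal F=\sum_{d\ge0}p_*(\alpha\cap[Z_d]^\vir)|_\Sigma\;q^d$.
\end{prop}
\begin{proof}
We work modulo $q^b$ for a fixed $b$. By \eqref{subdiv} we may subdivide $\Sigma$, and we
may choose $\varepsilon$ as small as we like.

Near a point of $S$ only finitely many radicals occur, and all of them lie in the radical
at that point. By Lemma~\ref{lemma:hodge}(c) and the compactness of $\Sigma$, the following
therefore holds after subdividing. For each simplex $\Delta$ the radical of $M_\Delta$ has a
basis whose elements $u$ satisfy
\begin{equation}\label{short}
|(u,z)|\le\tfrac12\qquad\text{for all }t\in\Delta\text{ and }z\in F_t
\text{ with }Q(z)\le b.
\end{equation}

Let $\Delta'$ be a face of $\Delta$. By \eqref{coercive}, \eqref{short} and compactness, for
small $\varepsilon$ we have $|(u,z)|<1$ at all points $z$ of the support of
$\varphi_{\Delta'}$ with $Q(z)\le b$. Now let $z=x+v$ with $x\in M_{\Delta,\BR}$ and
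$v\in M_{\Delta'}\setminus M_\Delta$. For some basis element $u$ the number $(u,z)=(u,v)$ is
a nonzero integer. So $\varphi_{\Delta'}$ vanishes at $z$ if $Q(z)<b$.

These are precisely the terms that prevent $\iota$ from being natural. Hence $\iota\varphi$
is a cocycle in $C(\Sigma,\sA_{<b})$. By Lemma~\ref{lemma:A+} it represents the image of
$\widetilde\Phi$. For $d<b$ the coefficient of $q^d$ in $\mathcal F$ is therefore
represented by the cochain
\begin{equation}\label{cochain}
\Delta\mapsto\sum_{v\in M_\Delta,\ Q(v)=d}\ \int_\Delta s(v)^*\Th\wedge\alpha(v).
\end{equation}

By \eqref{short}, every point of $Z_d$ over $\Delta$ lies on a sheet $v\in M_\Delta$. By
\eqref{coercive}, for small $\varepsilon$ the integrands in \eqref{cochain} are supported
in an arbitrarily small neighbourhood of $Z_d$. On such a neighbourhood $s^*\Th$ represents
the localized Euler class, and $p_*$ is the sum over the sheets. So \eqref{cochain}
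represents $p_*(\alpha\cap[Z_d]^\vir)$. For $d<0$ the space $Z_d$ is empty.
\end{proof}

\subsection{The transformation law}
\begin{prop}\label{prop:expansion}
There are functions $\mathcal F_n:\BH\to H^*(\Sigma)$, almost all zero, such that
$\mathcal F_n(\gamma\tau)=J(\gamma,\tau)^n\mathcal F_n(\tau)$ for $\gamma\in\SL_2(\BZ)$ and
\[ \mathcal F(\tau)=\sum_{r\in\BZ}(\operatorname{Im}\tau)^{-r}\,\mathcal F_{w-2r}(\tau). \]
\end{prop}
\begin{proof}
Let $H_\tau=H(\Sigma,\sK^0_\tau)$. By Lemma~\ref{lemma:av} it is isomorphic to
$H(\Sigma,\sK_\tau)$. So it is finite-dimensional, and it has a map
$\val_\tau:H_\tau\to H^*(\Sigma)$ with
\[ \val_{\gamma\tau}\circ\,\rho(\gamma,\tau)=\val_\tau,\qquad\gamma\in\SL_2(\BZ). \]
Let $\Psi_\tau=[\e(\tau Q)\overline\varphi]\in H_\tau$. By \eqref{average} we have
$\mathcal F(\tau)=\val_\tau(\Psi_\tau)$.

We claim that
\begin{equation}\label{borel}
\rho(g,\tau)\Psi_\tau=J(g,\tau)^{-w}\Psi_{g\tau},\qquad g\in B.
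\end{equation}
This is clear for unipotent $g$. For $g=\mathrm{diag}(a,a^{-1})$ we have
$[a]^*\overline\varphi=a^{\rk U}\,\overline{[a]^*\varphi}$, and hence
\[ \rho(g,\tau)\big(\e(\tau Q)\overline\varphi\big)
=a^{\frac12\rk W+\rk U}\,\e(a^2\tau Q)\,\overline{[a]^*\varphi}. \]
The exponent equals $k$ on every simplex. So \eqref{borel} follows from \eqref{scaling}.

The stabilizer $\mathrm{SO}(2)$ of $i\in\BH$ acts continuously on the Fr\'echet complex
$C(\Sigma,\sK^0_i)$. The cohomology is finite-dimensional, so the differentials have closed
images and the action on $H_i$ is continuous. We can thus write $\Psi_i$ as a finite sum
$\sum_n\Psi^{(n)}$ with
\[ \rho(g,i)\Psi^{(n)}=J(g,i)^{-n}\Psi^{(n)},\qquad g\in\mathrm{SO}(2). \]
For any $g\in\SL_2(\BR)$ with $gi=\tau$ set
\[ \mathcal F_n(\tau)=J(g,i)^n\val_\tau\big(\rho(g,i)\Psi^{(n)}\big). \]
This does not depend on $g$. Replacing $g$ by $\gamma g$ shows that it transforms with
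weight $n$. In particular it vanishes for odd $n$. Now take $g\in B$, so that
$J(g,i)=(\operatorname{Im}\tau)^{-1/2}$, and apply \eqref{borel}.
\end{proof}

\subsection{Conclusion}
Write $a_r=(\operatorname{Im}\tau)^{-r}\mathcal F_{w-2r}$. For
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c\ne0$ and
$t=-d/c$, Proposition~\ref{prop:expansion} gives
\begin{equation}\label{slash}
(c\tau+d)^{-w}\mathcal F(\gamma\tau)
=\sum_r a_r(\tau)\Big(\frac{\overline\tau-t}{\tau-t}\Big)^r.
\end{equation}
Using several values of $t$ and a Vandermonde determinant, we see that the $a_r$ are
smooth. The left side is holomorphic in $\tau$. Therefore
\[ \sum_r\Big(\frac{\partial a_r}{\partial\overline\tau}
+\frac{r\,a_r}{\overline\tau-t}\Big)\Big(\frac{\overline\tau-t}{\tau-t}\Big)^r=0 \]
for all $t\in\BQ$, hence identically in $t$. Let $r_0$ be the least index for which
$a_{r_0}$ is not identically zero. The leading term at $t=\overline\tau$ gives
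$r_0a_{r_0}=0$. So only indices $r\ge0$ occur.

Since
\[ \frac{\overline\tau-t}{\tau-t}=1-2i\operatorname{Im}(\tau)\frac{c}{c\tau+d}, \]
equation \eqref{slash} becomes
\[ (c\tau+d)^{-w}\mathcal F(\gamma\tau)
=\sum_{r\ge0}f_r(\tau)\Big(\frac c{c\tau+d}\Big)^r, \]
a finite sum in which the $f_r$ do not depend on $\gamma$. This also holds for $c=0$. By
another Vandermonde argument the $f_r$ are holomorphic. They have moderate growth, because
$\mathcal F$ is a power series with coefficients of polynomial growth. These properties
characterize quasimodular forms of weight $w$ \cite[Section 5.3]{Za}. With
Proposition~\ref{prop:coeff} this proves Theorem~\ref{thm:main}. \qed

\section{Homomorphisms and Gromov-Witten classes}
\subsection{Proof of Theorem~\ref{thm:hom}}
The principal polarization of $X$ identifies $\BV$ with $H_1(G)\otimes H_1(X)$, up to a Tate
twist. The tensor product of the two symplectic forms is even and unimodular of rank $4gh$.
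At each point of $S_{g,h}$ at most one factor degenerates. The logarithms of the monodromy
act on that factor only, and the square of their sum is zero since it has weight one. So
$\BV$ is of type II, and Theorem~\ref{thm:main} applies with $k=2gh$ and $c=gh$. \qed

\medskip
If $G$ is semi-abelian and $X$ is abelian, the stalk of $\BL$ is
$\mathrm{Hom}(H_1(X),H_1(G))$ and $\CN=\mathrm{Lie}\,G\otimes\mathrm{Lie}\,X$. The vector
$s(v)$ is the antilinear part of the real linear map $\mathrm{Lie}\,X\to\mathrm{Lie}\,G$
induced by $v$. This gives the description of $Z_d$ in the introduction.

\subsection{Proof of Corollary~\ref{cor:GW}}
We first remove the translations, following \cite[Section 3.3]{O}. If $n=0$ the class
vanishes. If $n>0$, let $\Mbar^0_d\subset\Mbar_{g,n}(\pi,d)$ be the locus where the first
marking maps to the origin. Let $\Gamma'$ be the pushforward of $\Gamma$ to
$\CX^{\times n}/\CX$; it has multiplicity $\ell=m-2h$. Then the $q^d$-coefficient of
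$\CC_g(\Gamma)$ is the pushforward of $\ev^*(\Gamma')\cap[\Mbar^0_d]^\vir$.

\subsubsection{The virtual class}
Let $S=\Mbar_{g,n}\times\CA_h$, with universal curve $\varpi:C\to S$ and markings $p_i$. Put
$\Lambda=H_1(X,\BZ)$ and $\mathfrak t=\mathrm{Lie}\,X$. As above,
$R^1\varpi_*\BZ\otimes\Lambda$ defines a variation of type II over the smooth curves, and
\[ \BL=R^1\varpi_*\BZ\otimes\Lambda,\qquad\CN=R^1\varpi_*\CO_C\otimes\mathfrak t. \]
Since $X$ contains no rational curves, the domain of a stable map is a stable curve. Push
forward the exponential sequence
\[ 0\to\Lambda\to\CO_C\otimes\mathfrak t\to\underline{\mathrm{Map}}(C,X)\to0 \]
after an arbitrary analytic base change. This identifies maps modulo translation with the
sections of $\BL$ on which $s$ vanishes. The degree of the map is $Q(v)$. Hence
$\Mbar^0_d=Z_d$.

The map $Z_d\to S$ is unramified, and its relative obstruction theory is the bundle $\CN$ in
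degree $1$. So the Gromov-Witten virtual class and the localized Euler class are both the
component of the expected dimension of $c(\CN)\cap s(C_{Z_d/S})$, where $s(C_{Z_d/S})$ is
the Segre class of the normal cone.

\subsubsection{The insertion}
Let $\widetilde\BL$ be the sheaf of relative cohomology groups
$H^1(C,\{p_1,\dots,p_n\};\Lambda)$. There is a map of exact sequences
\[
\begin{tikzcd}[column sep=small]
0\ar{r}&\Lambda^n/\Lambda\ar{r}\ar{d}&\widetilde\BL\ar{r}\ar{d}{\widetilde s}
&\BL\ar{r}\ar{d}{s}&0\\
0\ar{r}&\mathfrak t^n/\mathfrak t\ar{r}
&R^1\varpi_*\CO_C(-\sum p_i)\otimes\mathfrak t\ar{r}&\CN\ar{r}&0.
\end{tikzcd}
\]
Compose $\widetilde s$ with a smooth linear retraction onto $\mathfrak t^n/\mathfrak t$. The
result descends to a smooth map
\[ \epsilon:|\BL|\to\CX^{\times n}/\CX \]
which is additive on sections of $\BL$.

Suppose $v$ is the class of a map $f$. Then $v$ is represented by the differences of local
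lifts of $f$ to $\mathfrak t$. For a lift $\widetilde v$ of $v$, the class
$\widetilde s(\widetilde v)$ is therefore the image of the values of these local lifts at the
markings. So, up to a universal sign which we absorb, $\epsilon=\ev$ on $Z_d$.

The cohomology of the flat torus bundle $\CX^{\times n}/\CX$ is computed by translation
invariant forms. In local flat real coordinates $z$ on the fibers, $\Gamma'$ is thus
represented by a closed form $\sum_{|I|=\ell}\beta_I\wedge dz^I$ with $\beta_I$ pulled back
from the base. The form $\epsilon(v)^*dz$ is linear in $v$. Hence the pullback under
$\epsilon$ is an insertion of degree $\ell$. Theorem~\ref{thm:main} gives quasimodularity of
weight $2gh+m-2h$. \qed

\section{Genus $2$ logarithmic invariants}
We prove Theorem~\ref{thm:corner}. Put $Y=\Mbar_{1,1}^2\times\Abar_1^2$. Its four factors
carry curves $E_1,E_2,E_1',E_2'$ with Hodge line bundles $\BE_i$ and $\BE_j'$.

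\subsection{Splitting the curve}
Let $\sM$ be the space obtained from the logarithmic stable maps of genus $2$ by imposing
$f(p_1)=0$ and pulling back along $\gl$. The integral in Theorem~\ref{thm:corner} is the
generating series of the degrees of its virtual class.

The relative logarithmic cotangent bundle of $\overline\pi$ is the pullback of
$\BE_1'\oplus\BE_2'$. Its sections pull back to sections of the dualizing sheaf of the
source, and their residues are the contact orders at the nodes. Such a section has no
residue at a separating node, and it vanishes on a rational component all of whose nodes are
separating. So $f$ contracts every such component. By stability the only one is the
three-pointed line, which maps to the origin.

Near the origin $\overline\pi$ is smooth and strict. So the lengths of the two separating
nodes are free summands of the basic monoid, and the Gysin map of $\gl$ sets their smoothing
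parameters to zero, as in the ordinary splitting axiom. Therefore $\sM$ parametrizes:
\begin{itemize}
\item semistable logarithmic models $C_1,C_2$ of $E_1,E_2$ over a common base, and
\item four logarithmic maps $f_{ij}:C_i\to E_j'$ which preserve the origins,
\end{itemize}
subject to stability. Semistable models are log \'etale over $\Mbar_{1,1}$. So the
logarithmic obstruction theory of $\sM$ relative to $Y$ is the bundle
\[ \CN=\bigoplus_{i,j}\BE_i^\vee\otimes\BE_j'^{\,\vee} \]
in degree $1$.

\subsection{The moduli space}
Fix the degrees $n_{ij}=\deg f_{ij}$. Let $\mathsf G$ be the graph with vertices
$E_1,E_2,E_1',E_2'$ which has an edge from $E_i$ to $E_j'$ when $n_{ij}>0$. It is a forest or
a $4$-cycle. Let $\kappa$ be its number of connected components, and choose a vertex in each.
This defines a map $\sM\to\Abar_1^{\kappa}$.

If $\mathsf G$ is a $4$-cycle and the curves are smooth, we have the endomorphism
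\[ \phi=f_{12}^\vee f_{22}f_{21}^\vee f_{11}\in\mathrm{End}(E_1). \]

\begin{lemma}\label{lemma:logsmooth}
The points with $\phi\notin\BZ$ are isolated and reduced. At all other points
$\sM\to\Abar_1^\kappa$ is log \'etale.
\end{lemma}
\begin{proof}
A pointed logarithmic map between a smooth and a nodal curve of genus $1$, in either
direction, is constant. So within one component of $\mathsf G$ the curves are all smooth or
all nodal. Constant maps deform uniquely, so we can treat the components separately.

Suppose the curves are smooth. An isogeny deforms uniquely with its source, and also with its
target. This settles the case of a tree. For the $4$-cycle it remains to deform $\phi$. An
integer deforms with the curve, while a complex multiplication lifts to no nontrivial first
order deformation.

Suppose the curves are nodal, and work over an Artinian logarithmic base. Each curve is a
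subdivision of a logarithmic Tate curve \cite{KKN}. Its universal cover is an infinite chain of
lines with a logarithmic coordinate $z$, and the deck group acts by $z\mapsto tz$. Here $t$ is
the Tate parameter, a section of the logarithmic structure of the base.

A map $f_{ij}$ lifts to a logarithmic function $z'$ on the chain. Its divisor on each line has
degree zero, so it has the same slope $b$ at all nodes. Then $z'/z^b$ comes from the base, and
it equals $1$ because $f_{ij}$ preserves the origin. Thus $f_{ij}$ is the map $z\mapsto z^b$,
and it descends to the quotients precisely when
\begin{equation}\label{tate}
t_i^{\,b}=(t_j')^{a}
\end{equation}
for an integer $a$.

The subdivisions $C_i$ are determined by characteristic monoids, so they lift uniquely along
strict infinitesimal extensions. A deformation is therefore the same as a lift of a
homomorphism from the abelian group $P$, with generators the Tate parameters and relations
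\eqref{tate}, to the group completion of the logarithmic structure. Since the component is
connected, $P$ has rank at most $1$. Since the Tate parameters have infinite order, the rank is
$1$. So each $t_i$ or $t_j'$ generates a subgroup of finite index. In characteristic zero a
lift of this one parameter extends uniquely to $P$.
\end{proof}

It follows that the locus of smooth curves is dense in $\sM$. On a log smooth component the
virtual class is the Euler class of the obstruction bundle, whose $K$-class is
$\CN-T^{\log}_Y+T^{\log}_\sM$. We have $T^{\log}_{\Abar_1}=\BE^{-2}$, and a map $f_{ij}$ of
positive degree identifies $\BE_i$ with $\BE_j'$. So this $K$-class is
\begin{equation}\label{obs}
\bigoplus_{n_{ij}=0}\BE_i^\vee\otimes\BE_j'^{\,\vee}\quad\text{for a forest},\qquad\qquad
\BE_1^{-2}\quad\text{for the $4$-cycle}.
\end{equation}

\subsection{Evaluation}
Let $\lambda,\lambda'$ be the Hodge classes on $\Abar_1\times\Abar_1$, and recall that
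$\int_{\Abar_1}\lambda=\frac1{24}$. For $n>0$ let $I_n$ be the closure of the pushforward of the
stack of isogenies of degree $n$. It has degree $\sigma_1(n)$ over either factor. Put
$I_0=-\lambda-\lambda'$. Then
\[ \sum_{n\ge0}I_nq^n=24G_2\cdot(\lambda+\lambda'). \]
The coefficient of $\lambda_1\lambda_2\lambda_1'\lambda_2'$ in $\prod_{i,j}(\lambda_i+\lambda_j')$
is $2$. Hence
\begin{equation}\label{naive}
\sum_{n_{ij}\ge0}q^{\sum n_{ij}}\int_Y\prod_{i,j}\mathrm{pr}_{ij}^*I_{n_{ij}}=2G_2^4.
\end{equation}
We compare the virtual degree of $\sM$ with \eqref{naive} term by term.

\subsubsection{Forests}
The intersection of the divisors $\mathrm{pr}_{ij}^*I_{n_{ij}}$ with $n_{ij}>0$ is finite over
$\Abar_1^\kappa$, and its components have dimension at least $\kappa$. So it is a proper
intersection with no component in the boundary, and its class is the pushforward of $[\sM]$. By
\eqref{obs} the virtual degree equals the corresponding term of \eqref{naive}.

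\subsubsection{The $4$-cycle}
Call the four degrees $n_1,\dots,n_4$ in cyclic order, and put $n=n_1n_2n_3n_4$. The term in
\eqref{naive} is $2\prod_i\sigma_1(n_i)$.

A point of $\sM$ with smooth curves is a pair $(E,\phi)$ with $\deg\phi=n$, together with a
filtration of $\ker\phi$ whose quotients have orders $n_1,\dots,n_4$. We first count the pairs
alone. Those of trace $t$ with $t^2<4n$, weighted by automorphisms, contribute the Hurwitz class
number $H(4n-t^2)$. By \eqref{obs}, an integer $\phi=\pm\sqrt n$ contributes
$\int_{\Abar_1}(-2\lambda)=-\frac1{12}=H(0)$. The Kronecker-Hurwitz relation \cite{Hu} evaluates
the total:
\[ K(n):=\sum_{t^2\le4n}H(4n-t^2)=2\sigma_1(n)-\sum_{ab=n}\min(a,b). \]

In the Hecke algebra of lattices of rank $2$ write
\[ T_{n_1}T_{n_2}T_{n_3}T_{n_4}=\sum_{e^2\mid n}c_e\,\langle e\rangle\,T_{n/e^2}, \]
where $\langle e\rangle$ is scaling by $e$. The number of filtrations of $\ker\phi$ is
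$\sum_{e\mid\phi}c_e$. So the virtual degree is $\sum_ec_eK(n/e^2)$.

By the Hecke relations, the assignment
\[ \langle e\rangle\mapsto[1],\qquad T_n\mapsto\sum_{ab=n}b\,[a/b] \]
is a ring homomorphism to the group ring of $\BQ_{>0}$. The linear form
$[x]\mapsto2-\min(x,1)$ sends the image of $T_n$ to $K(n)$. Applying it to the product gives the
virtual degree
\[ 2\prod_i\sigma_1(n_i)-\sum_{a_ib_i=n_i}\min(a_1a_2a_3a_4,\,b_1b_2b_3b_4). \]
Summing over all degrees we obtain $2G_2^4-\Xi$.

\subsection{The series $\Xi$}
\begin{lemma}\label{lemma:asymp}
Let $L=\log(1/t)$. There is $C>0$ such that, for all small $t>0$,
\[ C^{-1}t^{-6}L^3\le\Xi(e^{-t})\le Ct^{-6}L^4. \]
\end{lemma}
\begin{proof}
The Fourier transform of $e^{-|x|/2}$ gives, for $A,B>0$,
\[ \min(A,B)=\frac1{2\pi}\int_\BR\frac{A^{1/2+ir}B^{1/2-ir}}{r^2+1/4}\,dr. \]
Hence
\[ \Xi(q)=\frac1{2\pi}\int_\BR\frac{g_r(q)^4}{r^2+1/4}\,dr,\qquad
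g_r(q)=\sum_{a,b\ge1}\sqrt{ab}\,\cos\Big(r\log\frac ab\Big)q^{ab}. \]
At $q=e^{-t}$ the integrand is nonnegative and $|g_r|\le g_0$. The number of pairs with
$ab\le x$ is asymptotic to $x\log x$, so $g_0\asymp t^{-3/2}L$. This proves the upper bound.

From $\cos x\ge1-x^2/2$ we also get
\[ g_0-g_r\le\frac{r^2}2\sum_{a,b}\sqrt{ab}\,\log^2(ab)\,e^{-abt}=O\big(r^2t^{-3/2}L^3\big). \]
So $g_r\ge g_0/2$ for $|r|\le\delta/L$, with $\delta>0$ independent of $t$. This proves the lower
bound.
\end{proof}

Suppose that $2G_2^4-\Xi$ is a finite linear combination of quasimodular forms for subgroups of
finite index. Then so is $\Xi$. Expanding at the cusp $0$, we find that $\Xi(e^{-t})$ is a Laurent
polynomial in $t$ up to an error which tends to zero. This contradicts Lemma~\ref{lemma:asymp} and
completes the proof of Theorem~\ref{thm:corner}. \qed

\end{document}
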